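\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}{Observation}
\newtheorem{remark}{Remark}
\newcommand{\LIS}{\mathsf{LIS}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\score}{\mathsf{score}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\est}{\mathsf{est}}

\begin{document}
\title{Streaming Longest Increasing Subsequence\\ Polynomially Below the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we show that randomization saves a polynomial amount of memory for approximating the longest increasing subsequence (\textsf{LIS}) of a stream. For every constant $\epsilon>0$ there is a $\delta>0$ such that the length of the \textsf{LIS} of $n$ polynomially bounded integers can be approximated within a factor $1+\epsilon$ in a single pass with $O(n^{1/2-\delta})$ bits of memory. The bound $\tilde O(\sqrt n)$ dates from 2007. It is known to be tight for deterministic algorithms, and whether it is tight for randomized algorithms has been a well-known open problem.

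Our algorithm rests on a sampling theorem for longest paths in arbitrary directed acyclic graphs of polynomial size. If the edge weights receive hidden increases, a polynomially small fraction of the layers, chosen obliviously, suffices to certify a constant fraction of the increase along any path on which it is well spread.
\end{abstract}

\section{Introduction}
The \textsf{LIS} problem asks for the length of a longest strictly increasing subsequence of $\langle a_1,\ldots,a_n\rangle$. In the streaming model, the sequence is read once from left to right and the goal is to use little memory. Patience sorting stores one element for each length, and so solves the problem exactly with memory $\tilde O(\LIS)$.

Gopalan, Jayram, Krauthgamer and Kumar~\cite{GJKK} give a deterministic $(1+\epsilon)$-approximation with memory $\tilde O(\sqrt n)$. G\'al and Gopalan~\cite{GG} and Erg\"un and Jowhari~\cite{EJ} prove that deterministic algorithms need memory $\Omega(\sqrt n)$ for small constant $\epsilon$, even with a constant number of passes. The randomized case was left open. Chakrabarti~\cite{Cha} shows that the communication problems behind both lower bounds become easy with randomness, but this does not yield an algorithm. Saks and Seshadhri~\cite{SS13} give a randomized algorithm with memory $\tilde O(n/\LIS)$. Both their algorithm and patience sorting need memory $\sqrt n$ when the solution size is about $\sqrt n$.

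Mitzenmacher and Seddighin~\cite{MS} go below this barrier as an application of their grid packing technique. They use memory $\tilde O(n^{2/5+\kappa})$ for an $O(1/\kappa)$ approximation. Their algorithm takes three passes and needs \emph{advisory help}, meaning that the input is rearranged in an order of the algorithm's choice.

In this work, we obtain a polynomial improvement in the standard model: one pass, the original order, and approximation factor $1+\epsilon$.

\begin{theorem}\label{thm:main}
For all constants $\epsilon>0$ and $c\ge1$ there are a constant $\delta>0$ and a randomized algorithm that reads $a_1,\ldots,a_n\in\{1,\ldots,n^c\}$ once, uses $O(n^{1/2-\delta})$ bits of memory, and with probability at least $1-1/n$ reports a number between $(1-\epsilon)\LIS$ and $\LIS$.
\end{theorem}

\begin{table}[!htbp]
\centering
\begin{tabular}{|l|c|c|c|c|}
\hline
Setting & Passes & Approximation & Memory & Reference\\\hline
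deterministic & $1$ & $1+\epsilon$ & $\tilde O(\sqrt n)$ & \cite{GJKK}\\\hline
deterministic & $O(1)$ & $1+\epsilon$ & $\Omega(\sqrt n)$ & \cite{GG,EJ}\\\hline
randomized & $1$ & $1+\epsilon$ & $\tilde O(n/\LIS)$ & \cite{SS13}\\\hline
randomized, advisory help & $3$ & $O(1/\kappa)$ & $\tilde O(n^{2/5+\kappa})$ & \cite{MS}\\\hline
randomized & $1$ & $1+\epsilon$ & $O(n^{1/2-\delta})$ & Theorem~\ref{thm:main}\\\hline
\end{tabular}
\caption{Streaming bounds for approximating \textsf{LIS}.}
\end{table}

\begin{remark}
Theorem~\ref{thm:main} rules out a randomized lower bound of $n^{1/2-o(1)}$ and separates randomized from deterministic memory by a polynomial factor. It does not determine the right exponent: our $\delta$ is very small and depends on $\epsilon$ and $c$. We count all working memory, but we do not optimize the running time.
\end{remark}

\subsection{Related Work}
Sampling algorithms for \textsf{LIS} are given in~\cite{SS10,RSSS,ANSS}, and dynamic algorithms in~\cite{MS,KS,GJ}. Covering an optimal solution by a chain of rectangles, as we do, is a common step in this literature. Matsumoto and Kiyomi~\cite{MK} recently broke a different square-root barrier, for exact polynomial-time algorithms that may reread the input.

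Hierarchical sampling for alignment problems goes back to Andoni, Krauthgamer and Onak~\cite{AKO}. The closest works to ours in technique are the approximation schemes for edit distance of Mao and Rubinstein~\cite{MR} and of OpenAI~\cite{OAI}. From the latter we borrow the idea of reading older estimates at all children of a node and newer estimates only at sampled children. Both schemes use the fact that an optimal alignment is predictable at most scales. An increasing subsequence of length $\sqrt n$ can be irregular at every scale, and our sampling theorem uses no geometry. The estimator in Section~\ref{sec:base} is a nested form of the Bayesian mixture for logarithmic loss~\cite{CBL}. The subroutine in Appendix~\ref{sec:ss} is a variant of the algorithm of~\cite{SS13}.

\subsection{Preliminaries}
We view $a_i$ as the point $(i,a_i)$ and assume that $n$ is known and large. The horizontal and vertical side lengths of a rectangle are its \emph{duration} and its \emph{height}. Rectangles form a \emph{chain} if each lies entirely above and to the right of the previous one. Logarithms are in base $2$. The $O$ and $\tilde O$ notations hide dependence on $\epsilon$ and $c$, except that $O(\epsilon)$ is an absolute constant times $\epsilon$. \emph{With high probability} means with probability $1-n^{-A}$ for a constant $A$ as large as we need.

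\section{Summary of the Results and Techniques}
\subsection{Path Sampling}
Consider a directed acyclic graph whose vertices are grouped into $2^W$ consecutive cells. Every edge has a public value, and the edges inside a cell also have hidden nonnegative gains. We may open only a few cells. The obvious approach opens each cell with probability $s$ and collects an $s$ fraction of the gain of a path. We cannot simply scale this up by $1/s$, because among exponentially many paths some will look good only on the sample. Still, we show that a constant fraction can be certified.

\vspace{0.2cm}
\noindent\textbf{Theorem~\ref{thm:sample}}, [restated informally]. \textit{For graphs of size $2^{O(W)}$ there is a constant $\phi>0$ such that opening each cell with probability $2^{-\phi W}$ suffices to certify a $\phi$ fraction of the gain of any path whose gain is well spread over the cells.}
\vspace{0.2cm}

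The proof has two parts. We first solve instances of constant size. There we certify only a tiny fraction of the gain, but we open a far smaller fraction of the cells. We then compose this solution with itself. For this purpose we let the gains grow with a parameter $t$, and opening a cell lets us see it at a later value of $t$. In this form the advantages obtained at different scales add up.

The obstacle to composition is that a subproblem with few cells still has many vertices. We thin it out by rerouting the path through a small set of \emph{hubs}. The number of hubs needed at one scale is about the ratio between the numbers of vertices to which the path could be rerouted at that scale and at the next. These ratios telescope, so the composition loses almost nothing.

\subsection{From Path Sampling to Streaming}
Estimating a piece of the solution of length $b$ takes memory about $1/b$ times the number of points in its rectangle. Over all rectangles this comes to about $n/\LIS$. Path sampling lets each rectangle examine only a polynomially small fraction of its sub-rectangles and still remove a constant fraction of its error. A constant number of levels thus gives error $\epsilon$.

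We cannot afford a sampler for every range of values, since about $\sqrt n$ ranges may be promising at the same time. We therefore test random ranges for short periods and keep the lowest ones that pass. In each period, either a lower range does as well as the optimal one, or the optimal one has a fair chance of being kept.

\vspace{0.2cm}
\noindent\textbf{Theorem~\ref{thm:main}}, [restated informally]. \textit{\textsf{LIS} can be approximated within a factor $1+\epsilon$ in one pass with memory $n^{1/2-\Omega(1)}$.}

\section{Path Sampling}\label{sec:sampling}
We describe the problem as a game. An \emph{instance of order $W$} is a directed acyclic graph with a source, a sink, and the following data.
\begin{itemize}
\item Each vertex has a \emph{cell} in $\{1,\ldots,2^W\}$. Cells do not decrease along edges.
\item Each vertex $z$ has an integer \emph{price} $0\le x(z)\le W^3$, and the numbers $\pi(z)=2^{-x(z)}$ sum to at most $1$. In particular there are at most $2^{W^3}$ vertices.
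\item Each edge $e$ has values $L_e(0)\le L_e(1)\le\cdots\le L_e(W)$. These are all equal if $e$ joins different cells.
\end{itemize}
A \emph{strategy} first draws a \emph{credit} $\sigma\in\{0,\ldots,W\}$ for each cell, without seeing the instance. It then receives the graph, the cells, the prices, a number $G>0$, and all values $L_e(0)$. Inside a cell of credit $\sigma$ it also receives $L_e(t)$ for $t\le\sigma$. Finally it reports a number $Y$.

A \emph{witness} is a source--sink path $P$ with real numbers $v_e$ and $0\le g_e\le w_e$ on its edges such that
\[ L_e(t)\ge v_e+g_e\,t\qquad\text{for }0\le t\le W. \]
We call $g_e$ the slope and $w_e$ the weight of $e$, and we extend $v,g,w$ additively to subpaths. A set $I$ of consecutive cells stands for the subpath of $P$ inside it. We require that $w(P)>0$, that edges between different cells have weight $0$, and that an edge $e$ inside a cell $I_e$ satisfies
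\begin{equation}\label{eq:small}
w_e\le 2^{-W^{1/3}}w(I_e).
\end{equation}
Summing over the edges of positive weight, define
\[ H=\sum_e w_e\log\frac{w(P)}{w(I_e)},\qquad X=\sum_e w_e\,x(\text{tail of }e),\qquad U=\sum_e(w_e-g_e), \]
\[ \score_\rho(P)=W\,w(P)-C\bigl(W\,w(P)-H\bigr)-X/\rho-CWU. \]
The three subtracted terms are nonnegative. They penalize concentrated weight, expensive vertices, and missing slope.

The constants are as follows. Given $\rho_0\ge2$, let $k$ be a sufficiently large power of two, and put
\[ N=8k,\qquad W_0=k^{1000}\log N,\qquad C=k^{100},\qquad \psi=2^{-3k-5}/W_0. \]
We call a strategy for order $W$ a \emph{$(W,\alpha,\lambda,\rho)$-strategy} if it has the following properties on every instance.
\begin{description}
\item[Cost.] The credit of every cell satisfies $\E\,2^{\sigma}\le2^{\alpha W}$.
\item[Soundness.] With probability at least $0.9$, $Y$ is at most the value of the longest source--sink path under $L(W)$.
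\item[Gain.] For every witness with $G/2<w(P)\le G$, with probability at least $0.9$,
\[ Y\ge v(P)+\psi\bigl(\score_\rho(P)-\lambda W\,w(P)\bigr). \]
\end{description}

Both constructions below reroute the witness. Let $d(y,z)$ be the value of the longest $y$--$z$ path under $L(0)$, or $-\infty$ if there is none. A \emph{region} of a pair $(a,b)$ is a set $\{z:d(a,z)+d(z,b)\ge\theta\}$ with $\theta\in\mathbb R$. The regions of a pair are nested. Let $R^j(a,b)$ be the largest one with $\pi$-measure at most $2^{-j}$. For a subpath $Q$ of the witness from $a$ to $b$, let $R(Q)$ be the region of $(a,b)$ with $\theta=v(Q)$, and put $f(Q)=\log\pi(R(Q))$.

\begin{observation}\label{obs:region}
(i) $R(Q)$ contains every vertex $z$ of $Q$, so $-x(z)\le f(Q)\le0$. (ii) If $Q\subseteq Q'$ then $R(Q)\subseteq R(Q')$. (iii) If $R$ is a nonempty region of $(a,b)$ and $j=\lfloor-\log\pi(R)\rfloor$, then $0\le j\le W^3$, $R\subseteq R^j(a,b)$, and $\pi(R^j(a,b))\le2\pi(R)$.
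\end{observation}
\begin{proof}
Parts (i) and (ii) follow from $L_e(0)\ge v_e$. Part (iii) follows from $\pi(R)\le2^{-j}<2\pi(R)$.
\end{proof}

\subsection{A Strategy of Constant Order}\label{sec:base}
The point of the first lemma is that, as $k$ grows, its cost is smaller than any fixed power of $\psi$.

\begin{lemma}\label{lem:base}
There is a $(W_0,k^{-k/3},0,\rho_0)$-strategy.
\end{lemma}
\begin{proof}
Write $W=W_0$, $M=N/2-1$ and $m=k\log N$. A \emph{block} is an aligned group of $2^{W-jm}$ cells, where $0\le j<W/m$. We divide a block into $N$ equal \emph{parts}, numbered $0,\ldots,N-1$, and repeat this to depth $k$. The block itself is the part of depth $0$. The $N^k$ parts of depth $k$ are its \emph{leaves}.

\paragraph{An auxiliary game.} Fix a block $I$, vertices $a,b$ in $I$ with $d(a,b)>-\infty$, and $\gamma\in\{2^{-i}G:0\le i\le3W\}$. Put
\[ \tau=2^{-3k}N^k\gamma,\qquad \tau_i=3k^4\tau/N^i,\qquad \cost(y,z)=d(a,z)-d(a,y)-d(y,z). \]
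On the vertices reachable from $a$, the cost is nonnegative and satisfies the triangle inequality.

A \emph{position} is a triple $s=(J,y,z)$, where $J$ is a part of some depth $i$. The game starts at $(I,a,b)$. If $i<k$, a \emph{move} $\mu$ consists of a parity $p\in\{0,1\}$ and vertices $z_0,\ldots,z_M$ with
\[ \cost(y,z_0)\le\tau_i,\qquad \cost(z_M,z)\le\tau_i,\qquad \cost(z_{\xi-1},z_\xi)\le\tau_{i+1}\quad(1\le\xi\le M). \]
After the move, $\xi\in\{1,\ldots,M\}$ is drawn uniformly. The game continues at the position $s_{\mu,\xi}$ formed by part number $2\xi-p$ of $J$ and the pair $z_{\xi-1},z_\xi$. A position with $i<k$ and no move is lost. A position with $i=k$ is won if some $y$--$z$ path has value at least $d(a,z)-d(a,y)+\gamma$, where edges inside $J$ have value $L(1)$ and all others have value $L(0)$.

Suppose some way of playing wins with probability at least $2^{-k}$. Expand it over all outcomes. Use the winning paths at the won positions, and longest paths under $L(0)$ to connect everything else. This gives an $a$--$b$ path. There are at most $M^i$ positions of depth $i$, and each adds cost at most $2\tau_i$. Hence the path has value, under $L(W)$, at least
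\begin{equation}\label{eq:cert}
d(a,b)+2^{-k}M^k\gamma-4\tau_0\ \ge\ d(a,b)+(2^{k-1}-12k^4)\tau\ \ge\ d(a,b)+\tau.
\end{equation}

\paragraph{Estimating the game.} For a position $(J,y,z)$, let $\nu$ be the average of the distributions $\pi(\cdot\mid R^j(y,z))$ over those $0\le j\le W^3$ for which the region is nonempty. Give a move the prior $\nu(\mu)=\frac12\prod_\xi\nu(z_\xi)$.

Let $T=\lceil k^{5/4}\rceil$. For $1\le t\le T$ we define a random function $Z_t$ on positions, from depth $k$ upward. It is $1$ at won positions and $2^{-k}$ at lost ones. For the other positions of a given depth, draw uniform indices $\xi_1,\ldots,\xi_t$, take independent copies $Z^{(i)}$ of $Z_i$ on the next depth for $i\le t$, and set
\[ Z_t(s)=\frac{\sum_\mu\nu(\mu)\prod_{i\le t}Z^{(i)}(s_{\mu,\xi_i})}{\sum_\mu\nu(\mu)\prod_{i<t}Z^{(i)}(s_{\mu,\xi_i})}\ \in[2^{-k},1]. \]
This is an average of $Z^{(t)}(s_{\mu,\xi_t})$ with weights that are independent of $\xi_t$ and $Z^{(t)}$. By induction, $\E Z_t(s)$ is at most $2^{-k}$ plus the best winning probability from $s$.

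For the other direction, let $\Lambda(s)=\sum_{t\le T}\E\log Z_t(s)\ge-kT$. If we compute all $Z_t(s)$ from the same indices and copies, their product telescopes. Jensen's inequality then gives, for every nonempty set $A$ of moves,
\begin{equation}\label{eq:mix}
\Lambda(s)\ \ge\ \log\nu(A)+\min_{\mu\in A}\E_\xi\,\Lambda(s_{\mu,\xi}).
\end{equation}

\paragraph{The strategy.} For each block and each $t\le T$ we draw the indices for $8^k$ independent copies of $Z_t$. They are shared by all $a,b,\gamma$. A cell gets credit $1$ if it lies in a leaf that some copy may inspect, and credit $0$ otherwise. If for some $t$ the copies have average at least $3\cdot2^{-k}$ at $(I,a,b)$, we add a shortcut from $a$ to $b$ of value $d(a,b)+\tau$. We report the longest source--sink path using $L(0)$ and the shortcuts.

One copy follows $\binom{k+t-1}{k}\le(6k^{1/4})^k$ sequences of $k$ indices. Each sequence is uniform, and each leaf corresponds to at most one sequence. So a cell gets credit $1$ with probability at most $WT8^k(6k^{1/4}/M)^k\le k^{-k/2}$. This proves the cost bound.

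There are $2^{O(W^3)}$ averages. By Hoeffding's inequality, each differs from its mean by more than $2^{-k}$ with probability at most $2\exp(-2^{k+1})$. Thus with probability $0.9$ none does, and we assume this from now on. Every shortcut is then justified by~\eqref{eq:cert}, which proves soundness.

\paragraph{Even blocks.} We turn to the gain, and scale so that $w(P)=1$. Since $Y\ge v(P)$, we may assume that the score is positive. Then $W-H\le W/C$, $X\le\rho_0W$ and $U\le1/C$. Choose $j$ uniformly, a block $I$ of size $2^{W-jm}$ according to weight, and a leaf of $I$ according to weight. Consider three nonnegative quantities attached to $I$:
\begin{itemize}
\item the relative entropy of the leaf distribution with respect to the uniform one, which has mean at most $m/C$ by the chain rule;
\item the conditional expectation of $f(I)-f(\text{leaf})$, which has mean at most $\rho_0m$ by telescoping and Observation~\ref{obs:region};
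\item $1-g(I)/w(I)$, which has mean at most $1/C$.
\end{itemize}
Call $I$ \emph{even} if each quantity is at most $10$ times the stated bound and $w(I)\ge2^{-W-2}$. By Markov's inequality, for some $j$ the even blocks of that size have total weight at least $1/4$.

Let $I$ be even, let $a,b$ be the ends of its subpath, and choose $\gamma$ with $w(I)/8<N^k\gamma\le w(I)/4$. We show that we can go from $a$ to $b$ with value at least $v(I)+\tau$. Since $\tau\ge2^{-3k-3}w(I)$, this gives $Y\ge v(P)+\psi W$, which suffices. We may assume that $d(a,b)<v(I)+\tau$.

Call a leaf \emph{poor} if its slope is below $w(I)/(2N^k)$ or its value of $f$ is below $f(I)-k^6$. Put $f^*=\max\{f,f(I)-k^6\}$, where $f=-\infty$ on parts that $P$ misses. By Pinsker's inequality, the leaf distribution is within total variation $k^{-40}$ of uniform. Therefore at most a $k^{-4}$ fraction of the leaves are poor, and for a uniform leaf
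\begin{equation}\label{eq:fstar}
\E\,[f(I)-f^*(\text{leaf})]\le10\rho_0m+1.
\end{equation}
Give each edge $e=(y,z)$ of $P$ inside $I$ the \emph{slack} $d(a,z)-d(a,y)-v_e\ge0$. The slacks sum to less than $\tau$. Call a part of depth $i$ \emph{spoiled} if all its leaves are poor, or if the edges with tails in it have total slack above $\tau_i/3$. At most a $2k^{-4}$ fraction of the parts of each depth are spoiled, and $f=f^*$ on the others.

\paragraph{Following the witness.} We play as follows. At a position $(J,y,z)$ we give up if one of the $N$ subparts of $J$ is spoiled. Otherwise we choose $p$ uniformly and take each $z_\xi$ from $R(J_\xi)$, where $J_\xi$ is subpart number $2\xi+1-p$. So the next part lies between the two parts from whose regions its vertices were taken. Each cost in the definition of a move is at most the slack of three consecutive unspoiled parts of the relevant depth, so every such choice is a move. Every leaf position we reach is won, since its slope is at least $2\gamma$ and $\tau_k\le\gamma$.

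We next bound the prior of these moves. Let $J^\uparrow$ be the parent of $J$, with $I^\uparrow=I$. Suppose $J\ne I$. Let $b'$ be the last vertex of $P$ in the part before $J$, and $a'$ the first in the part after $J$. Consider the region of $(y,z)$ with threshold $d(y,b')+v(P[b',a'])+d(a',z)$. It contains every $R(J_\xi)$, and by the choice of $y$ and $z$ it is contained in $R(J^\uparrow)$. For $J=I$ the region $R(I)$ has the same properties. By Observation~\ref{obs:region}(iii), $-\log\nu(R(J_\xi))\le f(J^\uparrow)-f(J_\xi)+O(\log k)$. For either parity, our set $A$ of moves thus satisfies
\begin{equation}\label{eq:prior}
-\log\nu(A)\ \le\ O(k\log k)+\sum_{J'\text{ subpart of }J}\bigl(f^*(J^\uparrow)-f^*(J')\bigr).
\end{equation}

The number $2\xi-p$ is uniform in $\{1,\ldots,N-2\}$. So any descent has probability at most $(N/(N-2))^k\le2$ times its probability under the uniform descent. In particular, we give up with probability at most $2\cdot kN\cdot2k^{-4}\le1/2$. Under the uniform descent the expectations of the nonnegative sums in~\eqref{eq:prior} telescope, to at most $2N$ times~\eqref{eq:fstar}. Applying~\eqref{eq:mix} at every depth gives
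\[ \Lambda(I,a,b)\ \ge\ -O(\rho_0k^2\log k)-kT/2\ \ge\ -3kT/4. \]
Hence some $t$ has $\E Z_t(I,a,b)\ge2^{-3k/4}\ge4\cdot2^{-k}$, and the shortcut is added. Its value is $d(a,b)+\tau\ge v(I)+\tau$.
\end{proof}

\subsection{From Small Order to Large Order}
\begin{lemma}\label{lem:lift}
Let $W'\ge W_0$ and $1\le\rho\le\rho_0$, and let $W$ be a multiple of $W'$ with $W'^2\le W\le2^{W'^{1/10}}$. Put $S=2W^4+1$. If there is a $(W',\alpha,\lambda,\rho)$-strategy, then there is a
\[ \Bigl(W,\ \min\Bigl\{S\alpha,\ \alpha+\frac{\log S}{W'}\Bigr\},\ \lambda+W'^{-1/4},\ \frac{\rho}{1+W'^{-1/4}}\Bigr)\text{-strategy.} \]
\end{lemma}
\begin{proof}
Let $h=W/W'$. In this proof, a \emph{block of depth $j$}, for $0\le j\le h$, is an aligned group of $2^{W-jW'}$ cells. The blocks form a tree with $2^{W'}$ children per inner node.

\paragraph{Hubs.} There are at most $2^{3W^3}$ nonempty regions. For each $0\le i\le W^3$, fix a vertex set $\mathcal N_i$ that meets every region $R$ with $\pi(R)\ge2^{-i}$, and has $O(W^3(1+2^i\pi(R)))$ vertices in every region $R$. Such a set exists by the Chernoff bound: include each $z$ independently with probability $\min\{1,10W^32^i\pi(z)\}$.

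A vertex has \emph{rank} $s\ge0$ for the pair $(a,b)$ if $s$ is least such that it lies in $\mathcal N_{j+s}\cap R^j(a,b)$ for some $j\ge0$. We give $a$ and $b$ rank $0$. There are $O(W^62^s)$ vertices of rank $s$, and we give them the new price $s+8\lceil\log W\rceil$. The \emph{hubs} of $(a,b)$ are the vertices whose new price is at most $W'^2$. Their prices are valid for an instance of order $W'$.

\paragraph{The strategy.} Every block of depth less than $h$ draws $S$ independent copies of the given strategy, with its children as cells. The root has credit $0$. The credit of a child is that of its parent plus the largest credit that one of these copies gives it. The credit of a cell therefore satisfies $\E2^\sigma\le(1+S(2^{\alpha W'}-1))^h$. Since $1+S(y-1)\le\min\{y^S,Sy\}$ for $y\ge1$, the cost bound follows.

For a block $I$ of depth $j$, vertices $a,b$ in $I$ with $b$ reachable from $a$, and $0\le t\le jW'$, we define a number $T_I(a,b,t)$. If $j=h$, it is the longest $a$--$b$ path under $L(t)$. If $j<h$, let $A_I(a,b,t)$ be the longest path composed of entries $T_J(\cdot,\cdot,t)$ of children $J$ and of edges between different children. Form an \emph{inner instance} of order $W'$ on the hubs of $(a,b)$, with source $a$ and sink $b$. It has an edge $(y,z)$ whenever $z\ne y$ is reachable from $y$. At time $t'$ this edge has value $T_J(y,z,t+t')$ if both ends lie in the same child $J$, and $A_I(y,z,t)$ otherwise.

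For each $G'\in\{2^{-i}G:0\le i\le2W+1\}$, take the median answer of the $S$ copies on the inner instance. Let $Y_I(a,b,t)$ be the largest of these medians. Define $T_I(a,b,t)$ as the longest path composed of entries $A_I(\cdot,\cdot,t)$ and $Y_I(\cdot,\cdot,t'')$ with $t''\le t$. Thus $T_I$ is at least $d$, is nondecreasing in $t$, and is superadditive under concatenation. We report the entry of the root for the source, the sink and $t=0$. By induction, the credits allow us to compute $T_I(\cdot,\cdot,t)$ for all $t$ up to the credit of $I$.

There are at most $2^{3W^3}$ medians. An inner instance of $I$ is independent of the copies drawn by $I$. So a median violates soundness, or the gain for one fixed witness, with probability at most $2e^{-S/4}$. With probability $0.9$ there is no violation, for the inner witnesses chosen below. Soundness then follows by induction.

\paragraph{Zones and cores.} Fix a witness and scale so that $w(P)=1$. Put $q=\lceil\sqrt{W'}\rceil$ and $\kappa=2^{-3\lceil\log W\rceil}$. Lay the edges of $P$ along $[0,1)$ in order, with lengths $w_e$. For $u\in[0,1)$, let $z_u$ be the tail of the edge containing $u$. Let $P_u(r)$ be the longest subpath through $z_u$ with weight at most $r$ on each side of $z_u$, and let $f_u(r)=f(P_u(r))$. By Observation~\ref{obs:region}, $f_u$ is nondecreasing and takes values in $[-x(z_u),0]$.

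We make some random choices that are used only in the analysis. Choose $K$ uniformly from $\{2^q,2^{q+1},\ldots,2^{2q-1}\}$, and put $m_J=w(J)/K$. A block $J$ is \emph{light} if $0<w(J)\le2^{-3q}w(\text{parent of }J)$. Going down the tree, we \emph{split} a light block $J$ if its subpath has no vertex in a zone of an ancestor. To split $J$, divide its interval in $[0,1)$ into $K$ equal pieces. In each piece except the first and the last, choose a uniform point $u$ and call $P_u(\kappa m_J)$ a \emph{zone} of $J$. We use the same offset in all pieces of $J$.

By~\eqref{eq:small}, every edge in $J$ has weight at most $\kappa m_J$. So the zones of $J$ are disjoint and lie strictly inside its subpath, and the weight between consecutive zones is at least $(1-3\kappa)m_J$. All zones together have weight at most $2\kappa h\le W^{-2}$. Let $\hat g$ be the slope with the edges of all zones set to zero.

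Cutting the zones of a block and of its ancestors out of its subpath leaves at most $K$ subpaths. We call them the \emph{cores} of the block. Each core of a split block $J$ has weight at most $4m_J$.

\paragraph{Inner witnesses.} Let $Q$ be a core, from $a$ to $b$, of a block of depth less than $h$. Let $Z\subseteq Q$ be a zone of a child $J$. Choose a vertex of $\mathcal N_{\lceil-f(Z)\rceil}$ in $R(Z)$. Since $R(Z)\subseteq R(Q)\subseteq R^{\lfloor-f(Q)\rfloor}(a,b)$, its new price is at most
\[ y_Z=f(Q)-f(Z)+9\log W. \]
If $y_Z\le W'^2$ it is a hub, and we say that $Z$ is \emph{kept}. The inner witness of $Q$ goes from $a$ to $b$ through the hubs of the kept zones. If it has at least $K/W'$ edges inside a child $J$, each of them gets weight $m_J$. Its slope is the minimum of $m_J$ and $\hat g(Q')$, where $Q'$ is the core of $J$ that follows the zone of its tail. All other edges get weight and slope $0$. Condition~\eqref{eq:small} holds because $K/W'\ge2^{W'^{1/3}}$.

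Let $w'(Q)$ and $\score'(Q)$ be the weight and the score of this witness. The \emph{bonus} of $Q$ is $\max\{0,\psi(\score'(Q)-\lambda W'w'(Q))\}$ if $w'(Q)\ge2^{-2W}$, and $0$ otherwise. Let $\beta(Q)$ be the sum of the bonuses of $Q$ and of all deeper cores inside it. We claim that every core $Q$ of a block $I$ satisfies
\begin{equation}\label{eq:core}
T_I(a,b,t)\ \ge\ v(Q)+\hat g(Q)\,t+\beta(Q).
\end{equation}
At depth $h$ this holds with $\beta=0$. At a smaller depth, $Q$ consists of cores of children, zones of children, and edges between children. Bound each edge of the inner witness from below by concatenation: use~\eqref{eq:core} on the cores of children, and use $d$ everywhere else. Let $v'$ denote these bounds at $t'=0$. They grow with $t'$ at least at the slopes defined above. Passing through a vertex of $R(Z)$ instead of along $Z$ has value at least $v(Z)$. So the sum of $v'$ is at least the right side of~\eqref{eq:core} without the bonus of $Q$. The entry $A_I(a,b,t)$ achieves this sum, and the gain of the given strategy adds the bonus. This proves~\eqref{eq:core}. At the root we get $Y\ge v(P)+\beta(P)$, so it remains to add up the bonuses.

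\paragraph{The prices telescope.} Let $X'=\sum_Zm_Jy_Z$, summed over the zones $Z$ of all blocks $J$. Suppose $Z$ was created from the point $u$, and let $J^*$ be the nearest split proper ancestor of $J$. Then $Q\subseteq P_u(4m_{J^*})$, so
\[ y_Z\ \le\ F_J(u):=f_u(4m_{J^*})-f_u(\kappa m_J)+9\log W. \]
If there is no $J^*$, the first term is replaced by $0$. The function $F_J$ is nonnegative. Averaging over the offsets gives $\E X'\le\E\int_0^1\sum_JF_J(u)\,du$, where $J$ ranges over the split blocks containing $u$. For a fixed $u$,
\[ \sum_JF_J(u)\ \le\ x(z_u)+9h\log W+\sum_{J\ni u\text{ light}}\bigl(f_u(4m_J)-f_u(\kappa m_J)\bigr). \]
Averaged over $K$, the term of $J$ in the last sum is at most $\log(4/\kappa)/q$ times the increase of $f_u$ on $[\kappa2^{-2q}w(J),\,2^{2-q}w(J)]$. For the different light blocks containing $u$ these ranges are disjoint. Hence we can fix the random choices so that
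\begin{equation}\label{eq:price}
X'\le\bigl(1+O(W'^{-0.4})\bigr)X+9h\log W.
\end{equation}

\paragraph{The scores add up.} For a block $J$ of positive weight with parent $I$, put $h_J=\log(w(I)/w(J))$ and $s_J=W'-C(W'-h_J)$. By the chain rule, $\sum_Jw(J)s_J=W-C(W-H)$. Let $w'(J)\le w(J)$ be the inner weight placed in $J$. The logarithm in the inner entropy term of $J$ is at least $h_J-\log(w(I)/w'(Q))$. As $I$ has at most $K$ cores, $\sum_Qw'(Q)\log(w(I)/w'(Q))\le(2q+1)w(I)$. So the first two terms of all inner scores sum to at least $\sum_Jw'(J)s_J-O(hCq)$.

We compare this with $\sum_Jw(J)s_J$. Blocks that are not light have $s_J\le0$ and $w'(J)=0$. At each depth, the light blocks lose weight in the following ways.
\begin{itemize}
\item An unsplit light block lies inside a zone or contains an end of one. The latter happens for at most $2K$ children of each block. The loss is at most $W^{-2}+2K2^{-3q}$.
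\item A split block $J$ loses $3m_J$ at its ends, at most $w(J)/W'$ by having too few edges, and $m_J$ for each zone that is not kept.
\end{itemize}
Zones that are not kept have $y_Z>W'^2$. So the total loss over all depths is at most $2h/W'+X'/W'^2$. Moreover, $s_J\le W'+C\max\{0,h_J-W'\}$, and $\sum_Jw(J)\max\{0,h_J-W'\}\le1$ at each depth. Therefore
\[ \sum_Jw'(J)s_J\ \ge\ W-C(W-H)-X'/W'-O(hC). \]
The price terms of the inner scores sum to at most $X'/\rho$. The missing slope at each depth is at most $U+3\kappa+W^{-2}$. Combining these bounds with~\eqref{eq:price}, and using $C,\rho,\log W\le W'^{1/10}$, we get
\[ \sum_Q\score'(Q)\ \ge\ W-C(W-H)-\bigl(1+O(W'^{-0.4})\bigr)X/\rho-CWU-O(W'^{-0.4})\,W. \]
Finally, $\sum_Q\lambda W'w'(Q)\le\lambda W$. There are at most $h2^W$ cores of depth less than $h$, so those with $w'(Q)<2^{-2W}$ have total score at most $1$. This gives the stated gain.
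\end{proof}

\subsection{A Constant Fraction of the Gain from a Polynomially Small Sample}
\begin{theorem}\label{thm:sample}
For every integer $\rho\ge1$ there is a $\phi>0$ such that every large integer is within a factor $2$ of an integer $W$ with the following property. Consider a directed acyclic graph with a source, a sink, and at most $2^{\rho W}$ vertices and edges. Its vertices have cells in $\{1,\ldots,2^W\}$ that do not decrease along edges. Every edge has a public value, and every edge inside a cell has a hidden nonnegative gain.

There is an algorithm that samples a set of cells without seeing the graph, including each cell with probability at most $2^{-\phi W}$. From the public data, the gains in these cells, and a number $G>0$, it computes a number $Y$ such that:
\begin{enumerate}
\item With probability at least $0.9$, $Y$ is at most the longest source--sink path, gains included.
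\item Let $P$ be a source--sink path of total gain $\Gamma\in(G/2,G]$, with gain at most $2^{-(1-\phi)W}\Gamma$ in every cell. With probability at least $0.9$, $Y$ is at least the public value of $P$ plus $\phi\Gamma$.
\end{enumerate}
Its memory is polynomial in $2^{\rho W}$ and the bit length of the numbers.
\end{theorem}
\begin{proof}
Take $\rho_0=32\rho$. Start from Lemma~\ref{lem:base}, and apply Lemma~\ref{lem:lift} with $W_1=2^{20k}W_0$ and then $W_{i+1}=W_i^2$. In the last step we may choose any multiple of $W_i$ between $W_i^2$ and $W_i^4$, which gives enough values of $W$. The first step multiplies the cost $k^{-k/3}$ by $2^{O(k)}$, leaving it below $\psi/16$. The later steps add $O(\log W_1/W_1)\le\psi/16$ in total. Since $\sum_iW_i^{-1/4}\le1/8$, we obtain a $(W,\psi/8,1/8,16\rho)$-strategy.

Subdivide each edge inside a cell into $2^{\lceil W^{1/3}\rceil}$ edges that share its public value and its gain equally. Give every vertex the price $2\rho W$. For an edge with public value $p_e$ and gain $\gamma_e$, let
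\[ L_e(t)=p_e+\gamma_e\max\{0,\,t/W-\psi/4\}. \]
The gains of a cell are needed only if its credit exceeds $\psi W/4$. By Markov's inequality this has probability at most $2^{-\psi W/8}$. We run the strategy with parameter $G/W$, and item 1 is its soundness.

The path $P$ is a witness with $v_e=p_e-\psi\gamma_e/4$ and $g_e=w_e=\gamma_e/W$. Put $\phi=\psi/8\le1/(4C)$. Then its score is at least $(1-\frac14-\frac18)\Gamma$. So $Y$ exceeds the public value of $P$ by at least $\psi\Gamma/2-\psi\Gamma/4\ge\phi\Gamma$.

For the memory, note that an inner instance has no more vertices than the outer one, and that the sets $\mathcal N_i$ can be found by exhaustive search. Each level of the recursion stores polynomially many table entries and random indices. All table entries are sums of given values and dyadic multiples of $G/W$.
\end{proof}

\section{$1+\epsilon$ Approximation for \textsf{LIS} with Memory $O(n^{1/2-\delta})$}
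We obtain error $O(\epsilon)\LIS$ with memory $\tilde O(n^{1/2-\delta})$, which suffices after adjusting $\epsilon$ and $\delta$. We run several algorithms in parallel, each of which reports a lower bound on $\LIS$ with high probability, and we take the largest answer.

Patience sorting restricted to $n^{1/2-\delta}$ lengths handles $\LIS\le n^{1/2-\delta}$. Lemma~\ref{lem:measure} below, applied to the whole input with $a=\epsilon n^{1/2+\delta}$ and $b=n$, handles $\LIS\ge n^{1/2+\delta}$. For the remaining range we try every power of two $\ell$ between $n^{1/2-\delta}/2$ and $n^{1/2+\delta}$. The correct guess has $\ell\le\LIS<2\ell$.

\begin{lemma}\label{lem:measure}
Let $2\le a\le b\le n$, and mark each point independently with probability $\min\{1,\Theta(\log n/a)\}$. For a rectangle $R$, one can compute in one pass a number $\val(R)\le\min\{b,\LIS(R)\}$. With high probability, $\val(R)\ge\min\{b,\LIS(R)\}-a$, and the memory is at most $\log^{O(1)}n$ times the minimum of $b$ and the number of marked points in $R$. No memory is used before a marked point arrives in $R$.
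\end{lemma}
The proof is in Appendix~\ref{sec:ss}. We say that we \emph{measure} $R$ when we run this algorithm.

\subsection{Boxes}
We fix the parameters in the following order. Let $\rho=\lceil800(c+1)/\epsilon\rceil$, and let $\phi$ be given by Theorem~\ref{thm:sample} for $2\rho+6$. Let $D=\lceil(2/\phi)\ln(1/\epsilon)\rceil$, let $\eta\le\epsilon/(D+2)$ be a constant power of $1/2$, and let $p$ be a large constant. Take $W=\Theta(\log n)$ as in Theorem~\ref{thm:sample}. Let $B$ be the largest power of $4$ that is at most $2^{(1-\phi/2)W}$, and let $Z=2^{\phi W/4}$. We make $W/\log n$ so small that all quantities of the form $B^{O(\rho D)}$ below are at most $n^{0.005}$. Then we choose $0<\delta\le0.001$ with $n^{2\delta}\le Z\le\sqrt B$. Finally, we try every power of two $b_0\in[n^{0.47},n^{0.48}]$ and put $b_j=b_0/B^j$ for $0\le j\le D+1$.

An interval is \emph{canonical} if it has the form $[i2^s,i'2^s)$ with integers $s\ge0$ and $1\le i'-i\le p$, and $2^s\le n^c$. Every integer lies in $O(\log n)$ canonical intervals. A \emph{box of level $j$} is a product of two canonical intervals with duration at most $nb_j/(\eta\ell)$. It is \emph{short} if its duration is at most $nb_j/(Z\ell)$, and \emph{long} otherwise. We measure it with $a=\eta b_j$ and $b=b_j$, using one set of marks per level.

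The \emph{sub-boxes} of a box $R$ of level $j$ are the boxes of level $j+1$ inside $R$ whose duration and height are at least $B^{-\rho D}$ times those of $R$. There are $B^{O(\rho D)}$ of them. A sub-box is \emph{tall} if its height is at least $B^{-\rho}/2$ times that of $R$. At most $B^{\rho+2}$ sub-boxes are both long and tall.

\begin{lemma}\label{lem:forest}
If $\ell\le\LIS<2\ell$, then for some choice of $b_0$ there is a forest of boxes, with roots of level $0$ and leaves of level $D+1$, such that:
\begin{enumerate}
\item The roots form a chain of at most $\LIS/b_0$ boxes. The children of a box form a chain of at most $B$ of its sub-boxes.
\item Every box of level $j$ contains an increasing subsequence of length $(1-2\eta)b_j$, and its height is at least $B^{-\rho D}$ times that of its root.
\item On every root-to-leaf path, at least $D/2$ of the boxes of levels $2,\ldots,D+1$ are tall.
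\item There are at least $(1-O(\epsilon))\LIS/b_{D+1}$ leaves.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix an optimal solution and extend it periodically in both directions by translations by $(n,n^c)$. The \emph{frame} of a run of consecutive points is the half-open rectangle from its first point to the point that follows the run. Let $\Psi(r)$ be the average logarithm of the area of the frame of $r$ consecutive points. For $1\le r\le\LIS$ it is nondecreasing and lies in $[0,(c+1)\log n]$. There are at least $(\log n)/200$ choices of $b_0$. So for a uniform choice, and for the powers of two $F$ used below,
\begin{equation}\label{eq:area}
\E\,[\Psi(b_j)-\Psi(b_j/F)]\le200(c+1)\log F.
\end{equation}
Cut the solution, with a uniformly random shift, into nested \emph{pieces} of $b_0,b_1,\ldots,b_{D+1}$ points. The \emph{head} and \emph{tail} of a piece of level $j$ are its first and last $\eta b_j$ points. We discard the following pieces, together with everything inside them.
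\begin{itemize}
\item Pieces of level $0$ whose frame involves a point outside the original solution. They hold $O(b_0)$ of its points.
\item Pieces of level $j$ whose frame has duration above $nb_j/(\eta\ell)$. At each level they hold at most $\eta\ell$ further points.
\item Pieces whose frame has more than $p/4$ times the area of the frame of their head or tail. By~\eqref{eq:area} with $F=1/\eta$ and Markov's inequality, they hold an expected fraction at most $\eta$ at each level, if $p$ is large.
\item Pieces in the head or tail of their parent. They hold a $2\eta$ fraction at each level.
\item Pieces of level $D+1$ whose frame has less than $B^{-\rho D/2}$ times the area of the frame of their level-$0$ ancestor. By~\eqref{eq:area} with $F=B^{D+1}$, they hold an expected fraction at most $\epsilon$.
\end{itemize}
Fix $b_0$ and a shift for which an $O(\epsilon)$ fraction is discarded. Keep the remaining pieces of level $D+1$ and their ancestors.

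For each kept piece and each side of its frame, take the least $s\ge0$ such that the side has length at most $p2^s$, and round its ends inward to multiples of $2^s$. Each end moves by less than a $2/p$ fraction of the side. The resulting box therefore keeps at least half of each side, and contains the frame of the points between the head and the tail. Items 1, 2 and 4 follow. For item 3, the area of the frames shrinks by a factor of at most $B^{\rho D/2}$ along a root-to-leaf path. So it shrinks by more than $B^\rho$ in at most $D/2$ steps.
\end{proof}

\subsection{The Algorithm}
The algorithm has three parts. It keeps a growing set of \emph{registered} canonical intervals of values, which is initially empty.

\paragraph{Estimates.} We measure every short box $R$ of level at least $1$ and put $\est(R)=\val(R)$. A long box of level $1\le j\le D$ is \emph{tracked} if, when it starts, its interval of values lies in a registered interval that is at most $B^{\rho D}$ times as long. All other long boxes have $\est(R)=0$.

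A tracked box $R$ stores the estimates of its sub-boxes and defines a graph for Theorem~\ref{thm:sample}. Divide its time interval into cells of duration $nb_{j+1}/(Z\ell)$. There are at most $BZ/\eta+1\le2^W$ cells. Each long and tall sub-box $R'$ gives an edge with two new ends, both in the cell where $R'$ starts. This edge has public value $\est(R')$ and gain $\max\{0,\val(R')-\est(R')\}$. Whenever two such sub-boxes form a chain, we join the head of the first edge to the tail of the second. The joining edge has no gain. Its public value is the largest total estimate of a chain of sub-boxes that fits between the two. The source and the sink, which stand for the corners of $R$, are joined to these edges and to each other in the same way.

When $R$ starts, it draws $O(\log n)$ independent samples of cells. It measures the long and tall sub-boxes that start in a sampled cell. When $R$ ends, it takes the median answer of the samples for each power of two $G\in[\eta b_j,b_j]$. We let $\est(R)$ be the largest of these medians and the longest path under the public values.

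\paragraph{Thresholds.} For $0\le i\le2\ell/(\eta b_1)$ we keep a threshold $\theta_i$. It means that we have certified an increasing subsequence of length $i\eta b_1$ with all values below $\theta_i$. Initially $\theta_0=0$ and the other thresholds are infinite. For the duration of each canonical time interval, we keep a copy of the thresholds as they were at its start.

When a box $R$ of level $1$ ends, we \emph{offer} it with value $\est(R)$. Offering $R$ with value $y$ means the following. For each $i$ whose copied threshold is at most the bottom of $R$, we lower $\theta_{i'}$ to at most the top of $R$ for all $i'\le i+y/(\eta b_1)$.

\paragraph{Registration.} Each long box of level $1$ is \emph{tested} with probability $B^{-1/2}$. The decisions come from an $O(\log n)$-wise independent hash function, drawn afresh at the start of each time interval. A tested box is measured and is also offered with value $\val(R)$. It \emph{passes} if $\val(R)\ge(1-3\eta)b_1$.

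When such a time interval ends, we do the following for each of its copied thresholds. Among the passing boxes on this time interval whose bottom is at least the threshold, take the $B$ with the lowest tops, or all of them if there are fewer. Register every canonical interval that contains the interval of values of one of them.

\subsection{Analysis}
\begin{lemma}\label{lem:memory}
With high probability, the algorithm uses memory $\tilde O(n^{1/2-\delta})$.
\end{lemma}
\begin{proof}
There are $O(n^{0.04})$ thresholds, and the long boxes of level $1$ use $O(n^{0.05})$ time intervals. So at most $n^{0.1}$ intervals are ever registered. At any moment there are $\tilde O(n^{0.1}B^{\rho D})$ tracked boxes, each with a graph of size $B^{O(\rho D)}$. Everything except the measurements thus takes memory $O(n^{0.2})$.

Fix a moment and a level. Each point lies in $\tilde O(1)$ boxes, and the durations of boxes are bounded. So with high probability the numbers of marked points in the current boxes sum to $\tilde O(n/\ell)$. Over the short boxes the sum is $\tilde O(n/(Z\ell))$.

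Condition on the marks, and use the memory bound of Lemma~\ref{lem:measure}. The tested boxes take expected memory $\tilde O(n/(\ell\sqrt B))$, and each takes $\tilde O(n^{0.48})$. For the samples, we may pretend that every long box is tracked. A box is a sub-box of $\tilde O(1)$ boxes, so the expected memory is $\tilde O(2^{-\phi W}n/\ell)$. The samples of different boxes are independent, and those of one box account for at most $\tilde O(B^{\rho+2}n^{0.48})$. By Chernoff bounds, which also hold for $O(\log n)$-wise independence~\cite{SSS}, the total is $\tilde O(n/(Z\ell)+n^{0.49})=\tilde O(n^{1/2-\delta})$ with high probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We stop any run that exceeds the bound of Lemma~\ref{lem:memory}. A run reports $i\eta b_1$ for the largest $i$ with $\theta_i<\infty$.

For the analysis, imagine that $\val(R)$ is drawn for every box. The graph of a tracked box, including its gains, is independent of the samples of that box. So with high probability all medians satisfy item 1 of Theorem~\ref{thm:sample}, and item 2 for the paths used below. By induction on the level, $\est(R)\le\LIS(R)$ for all boxes. Hence every run reports at most $\LIS$.

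Now consider the correct $\ell$ and $b_0$, and the forest of Lemma~\ref{lem:forest}. For a box $R$ of the forest, let $\mu(R)$ be $(1-3\eta)b_{D+1}$ times the number of leaves below it. By Lemma~\ref{lem:measure}, $\val(R)\ge(1-3\eta)b_j\ge\mu(R)$ at level $j$. Let $\Delta(R)=\max\{0,\mu(R)-\est(R)\}$. Short boxes have $\Delta(R)=0$.

Suppose $R$ is tracked and has level $j$. Its long and tall children define a path whose public value is at least the total estimate of all its children. They start in different cells, and the gain of each such child $R'$ lies between $\Delta(R')$ and $b_{j+1}$. Let $\Gamma$ be their total gain. If $\Gamma\ge\eta b_j$, no cell holds more than a fraction $1/(\eta B)\le2^{-(1-\phi)W}$ of it, so Theorem~\ref{thm:sample} adds $\phi\Gamma$ to the estimate. Whether or not $\Gamma\ge\eta b_j$, we get
\[ \Delta(R)\ \le\ \eta b_j+(1-\phi)\sum_{R'\text{ tall}}\Delta(R')+\sum_{R'\text{ not tall}}\Delta(R'), \]
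where $R'$ ranges over the children of $R$.

Let $R$ be a box of level $1$ that starts after the interval of values of its root has been registered. Then all long boxes of levels $1,\ldots,D$ in its subtree are tracked. Unrolling the inequality and using item 3 of Lemma~\ref{lem:forest} gives
\begin{equation}\label{eq:deficit}
\Delta(R)\ \le\ D\eta b_1+(1-\phi)^{D/2}b_1\ \le\ 2\epsilon b_1.
\end{equation}

We go through the level-$1$ boxes of the forest in order. We maintain an index $i$, initially $0$, such that $\theta_i$ is at most the bottom of the current box $R$ when $R$ starts. Say that $R$ \emph{succeeds} if we offer a box on its time interval that lies between $\theta_i$ and the top of $R$, with value at least $\mu(R)-2\epsilon b_1$. In that case we can increase $i\eta b_1$ by at least $\mu(R)-3\epsilon b_1$. Otherwise we leave $i$ unchanged.

The box $R$ succeeds if it is short or if~\eqref{eq:deficit} applies. In the remaining case, let $\mathcal G$ be the set of level-$1$ boxes on its time interval that lie between $\theta_i$ and the top of $R$ and would pass if tested. This set contains $R$ and is independent of the hash function of the time interval.
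\begin{itemize}
\item If $|\mathcal G|>B$, then by Chebyshev's inequality some member is tested with probability at least $1-B^{-1/2}$, and $R$ succeeds.
\item If $|\mathcal G|\le B$, then $R$ is tested with probability $B^{-1/2}$. In that event it is among the $B$ lowest passing boxes, so the interval of its root is registered.
\end{itemize}
A root has at most $B$ children. In expectation, at most $\sqrt B$ of them fail in the first case, and the second case occurs at most $\sqrt B$ times before the registration. By Markov's inequality, with probability $1-o(1)$ at most $\epsilon\LIS/b_1$ boxes fail. By item 4 of Lemma~\ref{lem:forest}, the run then reports at least $(1-O(\epsilon))\LIS$. Taking the maximum over $O(\log n)$ independent repetitions makes the failure probability at most $1/n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AKO} A.~Andoni, R.~Krauthgamer, and K.~Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. In \emph{FOCS}, 2010.
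\bibitem{ANSS} A.~Andoni, N.~S. Nosatzki, S.~Sinha, and C.~Stein. Estimating the longest increasing subsequence in nearly optimal time. In \emph{FOCS}, 2022.
\bibitem{CBL} N.~Cesa-Bianchi and G.~Lugosi. \emph{Prediction, Learning, and Games}. Cambridge University Press, 2006.
\bibitem{Cha} A.~Chakrabarti. A note on randomized streaming space bounds for the longest increasing subsequence problem. \emph{Information Processing Letters}, 2012.
\bibitem{EJ} F.~Erg\"un and H.~Jowhari. On distance to monotonicity and longest increasing subsequence of a data stream. In \emph{SODA}, 2008.
\bibitem{GG} A.~G\'al and P.~Gopalan. Lower bounds on streaming algorithms for approximating the length of the longest increasing subsequence. In \emph{FOCS}, 2007.
\bibitem{GJ} P.~Gawrychowski and W.~Janczewski. Fully dynamic approximation of LIS in polylogarithmic time. In \emph{STOC}, 2021.
\bibitem{GJKK} P.~Gopalan, T.~S. Jayram, R.~Krauthgamer, and R.~Kumar. Estimating the sortedness of a data stream. In \emph{SODA}, 2007.
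\bibitem{KS} T.~Kociumaka and S.~Seddighin. Improved dynamic algorithms for longest increasing subsequence. In \emph{STOC}, 2021.
\bibitem{MR} X.~Mao and A.~Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702, 2026.
\bibitem{MK} N.~Matsumoto and M.~Kiyomi. Breaking the square-root space barrier for longest increasing subsequence. arXiv:2611.31831, 2026.
\bibitem{MS} M.~Mitzenmacher and S.~Seddighin. Dynamic longest increasing subsequence and the Erd\"os-Szekeres partitioning problem. arXiv:2101.07360, 2021.
\bibitem{OAI} OpenAI. An almost-linear approximation scheme for edit distance. Preprint, \texttt{github.com/openai/math}, 2026.
\bibitem{RSSS} A.~Rubinstein, S.~Seddighin, Z.~Song, and X.~Sun. Approximation algorithms for LCS and LIS with truly improved running times. In \emph{FOCS}, 2019.
\bibitem{SS10} M.~Saks and C.~Seshadhri. Estimating the longest increasing sequence in polylogarithmic time. In \emph{FOCS}, 2010.
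\bibitem{SS13} M.~Saks and C.~Seshadhri. Space efficient streaming algorithms for the distance to monotonicity and asymmetric edit distance. In \emph{SODA}, 2013.
\bibitem{SSS} J.~P. Schmidt, A.~Siegel, and A.~Srinivasan. Chernoff--Hoeffding bounds for applications with limited independence. \emph{SIAM Journal on Discrete Mathematics}, 1995.
\end{thebibliography}

\appendix
\section{A Variant of the Algorithm of Saks and Seshadhri~\cite{SS13}}\label{sec:ss}
Saks and Seshadhri run the usual dynamic program and forget old entries at random. We adapt their rule so that the number of points need not be known in advance.

\begin{proof}[Proof of Lemma~\ref{lem:measure}]
With high probability, every $\lceil a/2\rceil$ consecutive points of $R$ include a marked one. We start at the first marked point, losing at most $a/2$, and number the points of $R$ from there as $1,2,\ldots$. Let $\Lambda=A\ln^2n$ for a large constant $A$. Point $s$ draws a uniform $r_s\in[0,1]$, for which $O(\log n)$ bits suffice. It is still stored when point $i$ arrives if and only if
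\[ r_s\le\frac{\Lambda\,i}{a\,(i-s)}. \]
The right side decreases with $i$, so a forgotten point is never needed again. The label of a new point is one more than the largest label of a stored point of smaller value, or $1$ if there is none, capped at $b$. We report the largest label assigned, which is at most $\min\{b,\LIS(R)\}$.

Fix a longest increasing subsequence of the numbered points. With high probability the following holds for all $0\le s<i$: if more than $a(i-s)/(4i\ln n)$ of its points lie strictly between $s$ and $i$, then one of them is stored when $i$ arrives. Indeed, each is stored independently with probability at least $\min\{1,\Lambda i/(a(i-s))\}$.

Walk backward along the subsequence, moving from each point $i$ to the last earlier point $s$ of the subsequence that was stored when $i$ arrived, or to $s=0$ if there is none. The ratios $(i-s)/i$ sum to at most $1+\ln n$. So we skip at most $a/2$ points, which proves the lower bound on $\val(R)$.

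With high probability, $O((1+i/a)\log^3n)$ points are stored when point $i$ arrives, and $1+i/a$ is at most a constant times the number of marked points. Once $i$ exceeds $ab$, we stop forgetting at random and keep only the lowest point with each label. This cannot decrease any later label, and it stores at most $b$ points.
\end{proof}

\end{document}
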